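\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbf P}
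\newcommand{\triv}{\mathrm{triv}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\NA}{\mathrm{NA}}

\title{Quantized Mabuchi energies and valuations of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On any polarized manifold, we show that the quantized entropy at
parameter $\beta$ is computed by valuations that are monomial in
sections of degree $O(\beta)$, whatever the test configuration.
The threshold for uniform K-stability is therefore computed, up to
$O(1/m)$, on the bounded family of dual complexes given by sections
of degree $m$. We prove that the quantized thresholds converge at
the rate $1/\beta$, and that this rate is optimal in every dimension.
We also prove that a measure computing the divisorial stability
threshold dominates its quantizations up to a factor
$1+O(\beta^{-2})$. All constants depend only on the Hilbert polynomial.
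\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Yau--Tian--Donaldson problem asks for an algebraic test for the
existence of constant scalar curvature K\"ahler (cscK) metrics.
After Li~\cite{Li}, Boucksom--Jonsson~\cite{BJytd} and
Darvas--Zhang~\cite{DZ} gave such tests in terms of non-Archimedean
potentials and quantized Mabuchi energies. Trusiani~\cite{Tru} then
proved that uniform K-stability suffices. K-polystability does not
suffice, by an example of J.~Liu~\cite{Liu}; see also~\cite{TZ}.
Liu--Zhang~\cite{LZ} showed that quantized semistability at a single
finite parameter is equivalent to the existence of a unique cscK metric.

These criteria involve valuations of arbitrary complexity. For Fano
varieties much more is known. Blum--Liu--Xu~\cite{BLX} use Birkar's
complements~\cite{Birkar} to show that K-semistability can be tested
on the log canonical places of a bounded family of pairs.
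Xu~\cite{Xu} obtains quasi-monomial minimizers by the same method.
For other polarizations, the $\alpha$- and $\delta$-invariants are
computed by quasi-monomial valuations~\cite{KL}, and a proof of the
Jonsson--Musta\c t\u a conjecture~\cite{JM} is given in~\cite{Zhou}.
These results concern one valuation at a time. K-stability of a
general polarization is instead governed by measures~\cite{BJ2}.

We prove a boundedness theorem for all polarizations. It gives the
quantization parameter a geometric meaning: up to a fixed constant,
$\beta$ bounds the degree of every valuation that the quantized
entropy detects. We also find the optimal rate of convergence as
$\beta\to\infty$, and prove an a priori estimate for optimal measures.

Let $(X,L)$ be a connected smooth complex polarized manifold of
dimension $n\ge1$. Let $\cH$ be the set of potentials of its normal
ample test configurations, of arbitrary exponent. All functionals
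below are non-Archimedean; they are recalled in
Section~\ref{sec:prelim}. The Mabuchi functional is
$\cM=H+\cJ_{K_X}$, where $H$ is the entropy. For $\phi\in\cH$ and
$\beta>1$, put
\[
 \psi_\beta=P(\phi+\beta^{-1}A_X),\qquad
 e_\beta(\phi)=\beta\bigl(E(\psi_\beta)-E(\phi)\bigr),\qquad
 m_\beta=e_\beta+\cJ_{K_X}.
\]
Here $A_X$ is the log discrepancy and $P$ is the psh envelope.
The number $m_\beta(\phi)$ is the slope of the quantized Mabuchi
energy \cite[Theorem~9.5]{DZ}, \cite[Section~2.6]{LZ}.
We write $\lambda_\beta$ and $\lambda_\infty$ for the infima of
$m_\beta/J$ and $\cM/J$ over the nonconstant elements of $\cH$.

Let $\cQ_m$ be the set of valuations $v$ on $X$ for which there are
nonzero sections $s_0,\dots,s_n\in H^0(X,mL)$ such that, with
$h_j=s_j/s_0$,
\begin{equation}\label{eq:monomial}
 v\Bigl(\sum_I c_Ih^I\Bigr)=\min_{c_I\ne0}v(h^I)
\end{equation}
for every nonzero complex polynomial. Such a valuation is monomial
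on any log resolution of $\dv(s_0\cdots s_n)\in|(n+1)mL|$.
Thus $\cQ_m$ lies in the cones over a bounded family of dual
complexes. Let $\lambda^{(m)}$ be the infimum of $\cM/J$ over the
nonconstant potentials whose Monge--Amp\`ere measure is supported
on finitely many divisorial valuations in $\cQ_m$.

Throughout, $C$ denotes a positive constant depending only on the
Hilbert polynomial of $(X,L)$.

\begin{maintheorem}[Valuations of bounded degree]\label{main:bounded}
There is a constant $C$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\phi\in\cH$, every $\beta>1$ and every
$m\ge C\beta$, the measure $\MA(\psi_\beta)$ is supported on
finitely many divisorial valuations in $\cQ_m$.
\item For every $m\ge C$,
\[
 \lambda_\infty\le\lambda^{(m)}\le\lambda_\infty+\frac Cm.
\]
\end{enumerate}
\end{maintheorem}

The measure $\MA(\psi_\beta)$ attains the minimum in the variational
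formula \eqref{eq:variational} for $e_\beta(\phi)$. Hence part~(i)
is an exact statement: the quantized entropy depends only on a bounded
family of valuations. The degree bound is independent of the test
configuration and of its exponent.

\begin{corollary}[A criterion in bounded degree]\label{cor:criterion}
With $C$ as in Theorem~\ref{main:bounded}, the class $c_1(L)$
contains a unique cscK metric if and only if $\lambda^{(m)}>C/m$
for some $m\ge C$.
\end{corollary}

The proof of part~(i) does not use complements. We slice a test
configuration by the level sets of $n$ fixed rational functions.
For each of the resulting fibrations, a theorem of
Ambro--Cascini--Shokurov--Spicer~\cite{ACSS} gives a nef divisor of
degree $O(\beta)$. This plays the role of the positivity of relative
Bergman kernels of Berndtsson--P\u aun~\cite{BP}. Since a nonzero exact
differential on a compact curve has a pole of order at least two,
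these divisors give a lower bound for a Seshadri constant. A count
of sections finishes the proof.

Papazachariou~\cite[Theorem~4.8]{Pap} proved convergence of quantized
thresholds with error $O(\beta^{-1/2})$ under K-semistability.
Liu--Zhang~\cite[Proposition~8.9]{LZ} removed this assumption.
They bound $\lambda_\infty-\lambda_\beta$ between multiples of
$\beta^{-n}$ and $\beta^{-1/2}$.

\begin{maintheorem}[The optimal rate]\label{main:rate}
For every $\beta>1$,
\[
 0\le\lambda_\infty-\lambda_\beta\le\frac C\beta.
\]
In every dimension there is a polarized manifold with
$\lambda_\infty-\lambda_\beta\ge1/\beta$ for all $\beta>1$.
\end{maintheorem}

In particular, if $\lambda_\infty>0$, the critical parameter
of~\cite{LZ} is at most $\max\{1,C/\lambda_\infty\}$.

Our last result concerns exact minimizers. Let $\|\mu\|$ be the
energy of a measure, and let
$\sigma=\inf\cM(\phi)/\|\MA(\phi)\|$ be the divisorial stability
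threshold of~\cite{BJ2}. We call a finite-energy measure
$\mu=\MA(\phi)$ \emph{optimal} if $\cM(\phi)=\sigma\|\mu\|$.
For example, a K-semistable manifold without cscK metrics has an
optimal measure that does not come from a real product
configuration, by \cite[Theorem~A]{BJytd} and \cite{Tru}. Put
\[
 \theta=K_X-\sigma L,\qquad V=(L^n),\qquad
 c=V^{-1}(\theta\cdot L^{n-1}).
\]
When $\beta L+\theta$ is ample, let $\nu_\beta$ be the normalized
Monge--Amp\`ere measure of the envelope of $\beta\phi+A_X$ in this
class. A variational definition is given in
Lemma~\ref{lem:minimizing}.

\begin{maintheorem}[Domination for optimal measures]\label{main:domination}
Let $\mu$ be optimal, and let $\beta\ge1$ be such that
$\beta L+\theta$ is ample. Then
\begin{equation}\label{eq:domination}
 \nu_\beta\le\frac{(\beta+c)^nV}{((\beta L+\theta)^n)}\,\mu.
\end{equation}
The coefficient is at most $1+C/\beta^2$ for $\beta\ge C$.
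Consequently, $\mu(\cQ_m)\ge1-C/m^2$ for every $m\ge1$.
\end{maintheorem}

Thus $\nu_\beta$ converges to $\mu$ in total variation at the rate
$\beta^{-2}$. The model for \eqref{eq:domination} is the
arithmetic--geometric mean inequality on the contact set of an
envelope. Its proof uses a finite difference of energies in two
classes, in the spirit of the coupled equations of~\cite{HWN}.

If $K_X$ is numerically proportional to $L$, the coefficient in
\eqref{eq:domination} is one, and $\mu(\cQ_m)=1$ for large $m$.
We do not prove this for other polarizations. In particular, we do
not show that $\lambda^{(m)}=\lambda_\infty$ for some finite $m$.
Nor do we claim that the powers of $m$ in
Theorems~\ref{main:bounded} and~\ref{main:domination} are optimal.

\section{Preliminaries}\label{sec:prelim}

\subsection{Non-Archimedean energies}

We use the theory of Boucksom--Jonsson~\cite{BJ} on the Berkovich
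space $X^{\NA}$ over trivially valued $\C$. Divisorial valuations
include the trivial valuation $v_\triv$ and positive rational
multiples of orders of vanishing. For an ample real class $\eta$,
we write $\cE^1(\eta)$ for the finite-energy potentials, $E_\eta$ for
the volume-normalized energy, and
$\MA_\eta(u)=(\eta^n)^{-1}\eta_u^n$, where $\eta_u=\eta+dd^cu$.
The subscript is omitted for $\omega=c_1(L)$.

We normalize $\sup\phi=\phi(v_\triv)=0$, so that $J(\phi)=-E(\phi)$.
For a real class $\theta$, put
\[
 \cJ_\theta(\phi)=\frac1V\sum_{j=0}^{n-1}
 \int\phi\,\theta\wedge\omega_\phi^j\wedge\omega^{n-1-j}
 -\frac{n(\theta\cdot\omega^{n-1})}V\,E(\phi).
\]
The entropy is $H(\phi)=\Ent(\MA(\phi))$, where
$\Ent(\nu)=\int A_X\,d\nu$. The function $A_X$ is nonnegative and
lower semicontinuous. By the approximation theorems of
Li~\cite{Li} and Trusiani~\cite{Tru}, in the form
\cite[Lemma~6.2]{LZ},
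\begin{equation}\label{eq:threshold}
 \cM\ge\lambda_\infty J\quad\text{on }\cE^1(\omega).
\end{equation}

If $u_0,\dots,u_n$ are $\omega$-psh and $\phi\le u_i\le0$, then
\begin{equation}\label{eq:mixed}
 \int(-u_0)\,\omega_{u_1}\wedge\dots\wedge\omega_{u_n}
 \le(n+1)V\,J(\phi).
\end{equation}
Indeed, the energy pairing of $u_0,\dots,u_n$ is a sum of
nonpositive terms, one of which is minus the left-hand side.
The pairing is increasing in each variable, so it is at least
$(n+1)VE(\phi)$.

\subsection{Measures of finite energy}\label{sec:measures}

For a Radon probability measure $\nu$ and $u\in\cE^1(\eta)$, put
\[
 \|\nu\|_\eta=\sup_{u'}\Bigl(E_\eta(u')-\int u'\,d\nu\Bigr),\qquad
 J_\nu(u)=\|\nu\|_\eta+\int u\,d\nu-E_\eta(u)\ge0.
\]
We use the following results of \cite[Sections~7--12]{BJ}.
The space $\mathcal M^1$ of finite-energy measures and its strong
topology do not depend on $\eta$, and the energies for different
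$\eta$ are comparable. The operator $\MA_\eta$ is a bijection from
$\cE^1(\eta)/\R$ onto $\mathcal M^1$. The quantity
\[
 I(u,u')=\int(u-u')\bigl(\MA_\eta(u')-\MA_\eta(u)\bigr)
\]
defines a complete quasi-metric on these spaces, and
\begin{equation}\label{eq:IJ}
 \tfrac1{n+1}I(u,u')\le J_{\MA_\eta(u')}(u)\le I(u,u').
\end{equation}
There are dimensional constants $C_n$ and $0<\gamma_n\le1/2$ such that
\begin{equation}\label{eq:holder}
 \Bigl|\int(u-u')\,d(\nu-\nu')\Bigr|
 \le C_nI(u,u')^{\gamma_n}I(\nu,\nu')^{1/2}R^{1/2-\gamma_n},
\end{equation}
where $R$ is the maximum of $J(u)$, $J(u')$, $\|\nu\|$ and $\|\nu'\|$.

Take $\nu'=\delta_{v_\triv}$ and normalized potentials in
\eqref{eq:holder}. It follows that $\int u\,d\nu$ grows sublinearly
in $\|\nu\|$, uniformly for bounded $J(u)$. It also follows that
$\int(u_j-u)\,d\nu\to0$ uniformly for bounded $\|\nu\|$ when
$u_j\to u$ strongly.

By \cite[Theorems~2.12 and~2.15]{BJ2}, the energy is differentiable
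in the class. Its derivative $\nabla_\theta\|\nu\|$ is strongly
continuous, equals $\cJ_\theta(u)$ when $\nu=\MA(u)$, and satisfies
\begin{equation}\label{eq:derivative}
 \|\nu\|_{\omega+\varepsilon\theta}
 =\|\nu\|+\varepsilon\nabla_\theta\|\nu\|+o(\varepsilon)\|\nu\|
\end{equation}
uniformly in $\nu$. By homogeneity, $\nabla_\omega\|\nu\|=\|\nu\|$.
Finally, every $\nu\in\mathcal M^1$ is a strong limit of finitely
supported divisorial measures whose entropies converge to
$\Ent(\nu)$; see \cite{BJ2} and \cite[Proposition~6.3]{Li}.

\subsection{Envelopes on a model}\label{sec:models}

Let $\cY\to\PP^1$ be a smooth test configuration dominating
$X\times\PP^1$, with SNC central fiber $\cY_0=\sum b_YY$. Let
$\Sigma$ be the set of the valuations $v_Y=b_Y^{-1}\ord_Y|_{\C(X)}$.
For $a\in\R^\Sigma$, let $P_\eta(a)$ be the largest $\eta$-psh
function that is at most $a$ on $\Sigma$. We call $a$ \emph{tight}
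if $P_\eta(a)=a$ on $\Sigma$.

The measure $\MA_\eta(P_\eta(a))$ is supported where
$P_\eta(a)=a$ on $\Sigma$. It is therefore the unique minimizer of
\begin{equation}\label{eq:duality}
 \nu\longmapsto\|\nu\|_\eta+\int a\,d\nu
 \qquad\text{on }\Prob(\Sigma),
\end{equation}
and the minimum is $E_\eta(P_\eta(a))$. By the domination principle,
the potential of any measure on $\Sigma$ is $P_\eta(a)$ for a tight $a$.

Add a large constant to $a$, so that
$N=\eta_\cY+\sum b_Ya(v_Y)Y$ is big. Li's formula
\cite[Theorem~1.1]{LiF}, extended to real classes by continuity, reads
\begin{equation}\label{eq:mass}
 p_{v_Y}(\eta,a):=(\eta^n)\MA_\eta(P_\eta(a))\{v_Y\}
 =b_Y\,\langle N^n\rangle\cdot Y.
\end{equation}
The right-hand side is continuous on the big cone. It is positive
exactly when $Y\not\subset\mathbf B_+(N)$, and it is then $b_Y$ times
the restricted volume \cite{BFJ}. The difference
$b_Y(a-P_\eta(a))(v_Y)$ is the asymptotic order of vanishing of $N$
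along $Y$.

Suppose that $\phi\in\cH$ is determined on $\cY$, and take
$a=(\beta\phi+A_X)|_\Sigma$. The model function with these values
is at most $\beta\phi+A_X$ on all of $X^{\NA}$, and $P_\eta(a)$ is the
envelope of either function \cite[Lemma~2.1]{LZ}. Thus
$\MA_\eta(P_\eta(a))$ minimizes
$\|\nu\|_\eta+\int(\beta\phi+A_X)\,d\nu$ on all of $\mathcal M^1$.
For $\eta=\beta\omega$, this gives
\begin{equation}\label{eq:variational}
 e_\beta(\phi)=\min_{\nu\in\mathcal M^1}
 \bigl(\Ent(\nu)+\beta J_\nu(\phi)\bigr),
\end{equation}
with the minimum at $\MA(\psi_\beta)$. In particular,
$e_\beta\le H$.

\subsection{Uniform constants}

By Matsusaka's theorem, the polarized manifolds with a given Hilbert
polynomial form a bounded family. Fix an integer $\kappa\le C$ such
that $\kappa L\pm K_X$ are ample and, for all $m\ge\kappa$,
\begin{equation}\label{eq:sections}
 mL\text{ is very ample},\qquad
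 h^0(X,mL)-n\ge\frac{m^nV}{2\,n!}.
\end{equation}
Then \eqref{eq:mixed} gives $|\cJ_{K_X}|\le CJ$. A smooth divisor in
$|\kappa L|$ gives a test configuration with $H=1$ and
$J=n/(\kappa(n+1))$ \cite[Proposition~4.2]{LZ}. Since $J(\phi)$ and
$\|\MA(\phi)\|$ are comparable, $|\lambda_\infty|\le C$ and
$|\sigma|\le C$.

\section{Parameter estimates}

\subsection{The Mabuchi invariant of the envelope}

The next lemma uses the gap between $e_\beta(\phi)$ and
$H(\psi_\beta)$ to absorb the change in the Ricci energy.

\begin{lemma}[Comparison at finite parameter]\label{lem:comparison}
Let $\bar S=-n(K_X\cdot L^{n-1})/V$. For $\phi\in\cH$ and $\beta>1$,
\[
 \cM(\psi_\beta)\le m_\beta(\phi)
 +\frac{n\kappa+\bar S}\beta\,e_\beta(\phi)
 +\frac{n(n+1)^2\kappa^2}{4\beta}\,J(\phi).
\]
Moreover, $J(\psi_\beta)=J(\phi)-e_\beta(\phi)/\beta$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_\beta$. Since $A_X\ge0$ and $A_X(v_\triv)=0$, we have
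$\phi\le\psi\le0$ and $\sup\psi=0$. This gives the formula for
$J(\psi)$. Put
\[
 g=\psi-\phi\ge0,\qquad D=e_\beta(\phi)/\beta,\qquad
 I=I(\phi,\psi),\qquad
 T=\frac1V\sum_{j=0}^{n-1}\omega_\psi^j\wedge\omega_\phi^{n-1-j}.
\]
By \eqref{eq:variational} and \eqref{eq:IJ},
\begin{equation}\label{eq:gain}
 e_\beta(\phi)-H(\psi)=\beta J_{\MA(\psi)}(\phi)\ge\frac{\beta I}{n+1}.
\end{equation}
Since $g\ge0$ and $\kappa\omega-K_X$ is ample,
\begin{align*}
 \cJ_{K_X}(\psi)-\cJ_{K_X}(\phi)
 &=\int g\,K_X\wedge T+\bar SD\\
 &\le\kappa\int g\,\omega_\psi\wedge T
   -\kappa\int g\,dd^c\psi\wedge T+\bar SD.
\end{align*}
The difference formula for $E$ and its concavity give
\[
 \int g\,\omega_\psi\wedge T=(n+1)D-\int g\,\MA(\phi)\le nD.
\]
Next, $-\int g\,dd^cg\wedge T=I$, while \eqref{eq:mixed} gives
\[
 -\int\psi\,dd^c\psi\wedge T
 \le\int(-\psi)\,\omega_\psi\wedge T\le n(n+1)J(\phi).
\]
The Cauchy--Schwarz inequality now yields
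\[
 \cJ_{K_X}(\psi)-\cJ_{K_X}(\phi)
 \le(n\kappa+\bar S)D+\kappa\sqrt{n(n+1)J(\phi)\,I}.
\]
Subtract \eqref{eq:gain} and maximize the result over $I\ge0$.
\end{proof}

\subsection{Convergence and sharpness}

\begin{proof}[Proof of Theorem~\ref{main:rate}]
The lower bound follows from $e_\beta\le H$. For the upper bound, it
suffices to consider $\phi$ with
$m_\beta(\phi)\le\lambda_\infty J(\phi)$. Then
$e_\beta(\phi)=m_\beta(\phi)-\cJ_{K_X}(\phi)\le CJ(\phi)$.
Lemma~\ref{lem:comparison} and \eqref{eq:threshold} give
\[
 m_\beta(\phi)\ge\lambda_\infty J(\psi_\beta)-\frac C\beta J(\phi)
 \ge\Bigl(\lambda_\infty-\frac{C'}\beta\Bigr)J(\phi).
\]

For sharpness, let $X=\PP^1\times B$, where $B$ is an abelian variety
of dimension $n-1$, and let $L=\mathcal O(1)\boxtimes L_B$.
Put $D=\{0\}\times B$ and $\phi_s(v)=-s\min\{v(D),1\}$ for
$0\le s\le1$. Then
\[
 \MA(\phi_s)=(1-s)\delta_{v_\triv}+s\,\delta_{\ord_D},\qquad
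 E(\phi_s)=-s^2/2.
\]
The class contains a cscK metric, and $\phi_1$ is a product
configuration. Hence $\lambda_\infty=0$, $\cM(\phi_1)=0$, and
$\cJ_{K_X}(\phi_1)=-H(\phi_1)=-1$.
Since $A_X(v)\ge v(D)$, we have
$\phi_{1-1/\beta}\le\phi_1+A_X/\beta$, with equality at $v_\triv$ and
$\ord_D$. The domination principle gives
$\psi_\beta=\phi_{1-1/\beta}$. Thus $e_\beta(\phi_1)=1-1/(2\beta)$ and
$m_\beta(\phi_1)/J(\phi_1)=-1/\beta$.
\end{proof}

\section{Valuations of bounded degree}\label{sec:bounded}

This section proves the following algebraic statement.

\begin{proposition}[Degree bound]\label{prop:degree}
Let $\cY$ be as in Section~\ref{sec:models}. Let $M$ be an ample
$\Q$-divisor on $\cY$ such that $bL-M|_X$ is pseudoeffective on a
general fiber, where $b\ge1$. If a component $Y$ of $\cY_0$ satisfies
\[
 Y\not\subset\mathbf B_+(K_\cY+\cY_{0,\red}+\cY_\infty+M),
\]
then $v_Y\in\cQ_m$ for every $m\ge Cb$.
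\end{proposition}

\subsection{Reduction to a reduced component}

Let $t$ be the coordinate on $\PP^1$. Choose general sections
$z_0,\dots,z_n$ of $\kappa L$, and put $x_j=z_j/z_0$ and
$H_0=\dv(z_0)$. The divisor
\[
 G=\dv(dx_1\wedge\dots\wedge dx_n)+(3n+1)H_0
\]
is the sum of $2nH_0$ and a ramification divisor. It is effective,
and $CL-G$ is ample. On every birational model of $\cY$, we take the
canonical divisor to be the divisor of
\[
 \Omega=dx_1\wedge\dots\wedge dx_n\wedge dt/t.
\]

Choose $D\sim_\Q M$ to be a small multiple of a general very ample
divisor, and put $\Theta=\cY_{0,\red}+\cY_\infty+D$.
The pair $(\cY,\Theta)$ is log canonical, and it is klt over $\C^*$.
By hypothesis, $K_\cY+\The                                 ta$ is big and there is a nef $\Q$-divisor
$\Psi$ with
\begin{equation}\label{eq:contact}
 \Psi\le K_\cY+\Theta,\qquad\text{with equal coefficients along }Y.
\end{equation}

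Make the normalized base change $t\mapsto t^{b_Y}$. It is log crepant,
so these properties persist, although $\cY$ may now be singular.
We replace $Y$ by a component above it, which multiplies $v_Y$ by a
positive constant. Since $\cQ_m$ is invariant under scaling, we may
assume that
\begin{equation}\label{eq:reduced}
 \ord_Y(t)=1.
\end{equation}
Then $v=\ord_Y|_{\C(X)}$ is integer valued, and
$\ord_Y(\sum f_it^i)=\min_i(v(f_i)+i)$ for $f_i\in\C(X)$.

We compare $\Q$-Cartier divisors on different birational models by
pulling them back to a common one. We keep the name $Y$ for its
strict transforms.

\subsection{Positivity along a tower of fibrations}

For $0\le k\le n$, let $\mathbf K_k$ be the algebraic closure of
$\C(x_{k+1},\dots,x_n,t)$ in $\C(\cY)$, and put
\[
 \Omega_k=dx_{k+1}\wedge\dots\wedge dx_n\wedge dt/t.
\]
On models of $\mathbf K_k$, the canonical divisor is $\dv(\Omega_k)$.

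We use the following result of Ambro--Cascini--Shokurov--Spicer
\cite[Propositions~2.16 and~2.18, and Section~4]{ACSS}.
Let $f:Z\to T$ be a projective equidimensional toroidal contraction,
with $Z$ $\Q$-factorial and $(T,\Sigma_T)$ projective and log smooth.
Let $(Z,B)$ be log canonical, with $B\ge0$ supported on the toroidal
boundary and with vertical part $f^{-1}(\Sigma_T)$. Suppose that a
$(K_Z+B)$-minimal model program over $T$ ends with a minimal model
$f^+:(Z^+,B^+)\to T$. Then
\begin{equation}\label{eq:ACSS}
 K_{Z^+}+B^+-(f^+)^*(K_T+\Sigma_T)\quad\text{is nef}.
\end{equation}

\begin{lemma}[Nef divisors for the slices]\label{lem:nef}
There are smooth projective models $T_k$ of $\mathbf K_k$, with
morphisms $T_0\to\dots\to T_n=\PP^1$, with the following properties.
For each $k<n$, there are an SNC divisor $\Sigma_k\supset\{t=0\}$ on
$T_k$ and a nef $\Q$-divisor $P_k$ on a model of $\cY$ such that:
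\begin{enumerate}[label=\textup{(\roman*)}]
\item the map $f_k$ to $T_k$ sends $Y$ onto a component $S_k$ of
$\Sigma_k$;
\item $P_k\ge\Psi-f_k^*(K_{T_k}+\Sigma_k)$, with equal coefficients
along $Y$;
\item the pushforward of $P_k$ to $X\times\C^*$ is at most
$G\times\C^*+D$ along every prime divisor that dominates $\C^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by descending induction on $k$. Start with a contraction
from a model of $\cY$ to a model of $\mathbf K_k$ dominating $T_{k+1}$.
The theorem of Abramovich--Karu \cite{AK}, \cite[Theorem~2.2]{ACSS}
makes it an equidimensional toroidal contraction
$f:Z\to(T_k,\Sigma_k)$, with $Z$ $\Q$-factorial. The toroidal boundary
contains the strict transform of $\Theta$ and all divisors
exceptional over $\cY$. Its vertical components lie over $\Sigma_k$.
This gives (i) and $\{t=0\}\subset\Sigma_k$.

Define $B$ to have vertical part $f^{-1}(\Sigma_k)$, and coefficient
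$\max\{0,1-A_{\cY,\Theta}(F)\}$ along each horizontal prime divisor $F$.
The latter coefficients are less than one, because $(\cY,\Theta)$ is
klt over $\C^*$. By construction,
\begin{equation}\label{eq:chain}
 \Psi\le K_\cY+\Theta\le K_Z+B,
\end{equation}
with equalities along $Y$.

For small $\varepsilon>0$, the pair $(Z,B-\varepsilon f^*\Sigma_k)$ is
klt, and its log canonical divisor is big over $T_k$.
By~\cite{BCHM}, a minimal model program over $T_k$ terminates.
It is also a $(K_Z+B)$-program. Let $P_k$ be the nef divisor
\eqref{eq:ACSS}. When $k=0$, the map $f$ is an isomorphism and $P_0=0$.

On a common resolution, $(K_Z+B)-(K_{Z^+}+B^+)$ is effective and
exceptional over $Z^+$. Hence $K_{Z^+}+B^+-\Psi$ has effective
pushforward to $Z^+$. It is anti-nef over $Z^+$, so it is effective
by the negativity lemma. Thus
\[
 \Psi-f^*(K_{T_k}+\Sigma_k)\le P_k\le K_Z+B-f^*(K_{T_k}+\Sigma_k).
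\]
The outer terms agree along $Y$, which proves (ii).

For (iii), let $F$ be a prime divisor of $X\times\C^*$ dominating
$\C^*$. If $F$ dominates $T_k$, the last divisor above has coefficient
$\ord_F\Omega+\mult_FD$. Otherwise, $F$ maps onto a divisor $S$, with
ramification index $e\ge1$. The coefficient is then at most
$\ord_F\Omega-e\ord_S\Omega_k$. The identity $dx=-x^2d(1/x)$ gives
$e\ord_S\Omega_k\ge-2n\mult_F(H_0\times\C^*)$. Both bounds imply (iii).
\end{proof}

Put $S_n=\{0\}$. We obtain surjections $Y\to S_0\to\dots\to S_n$,
with $\dim S_k=n-k$, and the first map is birational.
By \eqref{eq:reduced}, $\ord_{S_k}t=1$. Choose $a_k$ so that
\[
 N_k=K_{T_k}+\Sigma_k-a_k\dv(t)
\]
has coefficient zero along $S_k$.

\begin{lemma}[A pole on every general fiber]\label{lem:pole}
Let $\Gamma$ be a component of a general fiber of $S_k\to S_{k+1}$.
The divisor $N_k|_\Gamma$ has a coefficient at most $-1$.
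\end{lemma}

\begin{proof}
Let $s\in S_{k+1}$ be the image of $\Gamma$, and choose local
coordinates $(z,t)$ on $T_{k+1}$ at $s$. Let $U\subset T_k$ be the
preimage of the disc $\{z=z(s)\}$. Since $s$ is general, generic
smoothness shows that $U$ is a smooth surface transverse to the strata
of $\Sigma_k$. Near $s$, the form $\Omega_{k+1}$ is a unit times
$t^a\,dz\wedge dt/t$ for some integer $a$. Write $x=x_{k+1}$.
By adjunction, $K_{T_k}|_U$ equals $\dv(dx\wedge dt/t)$ up to a
multiple of $\dv(t)$.

At a general point of $\Gamma$, take coordinates $(t,y)$ on $U$ and
expand $x=\sum_j\xi_j(y)t^j$. Since $dx\wedge dt\ne0$, there is a first
index $l$ for which $\xi_l$ is nonconstant. The function
\[
 q=t^{-l}\Bigl(x-\sum_{j<l}\xi_jt^j\Bigr)
\]
is meromorphic on $U$, and $\bar q=q|_\Gamma$ is nonconstant.
We have $dx\wedge dt/t=t^l\,dq\wedge dt/t$. The form $dq\wedge dt/t$
has a simple pole along $\Gamma$, with residue $\pm d\bar q$. Hence
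\[
 N_k|_\Gamma=\dv(d\bar q)+(\Sigma_k|_U-\Gamma)|_\Gamma.
\]
The last term is reduced. The curve $\Gamma$ is compact, so $\bar q$
has a pole, and $d\bar q$ has order at most $-2$ there.
\end{proof}

\subsection{A Seshadri bound and a count of sections}

The coefficientwise maximum of two nef $\Q$-divisors $D_1,D_2$ is a
nef divisor on a suitable model. Indeed, we may arrange that
$D_1-D_2=F_1-F_2$, where $F_1,F_2$ are effective with disjoint supports.
The maximum is $D_1+F_2=D_2+F_1$, and no curve lies in both supports.
Define the nef divisor
\[
 \Lambda=\max\bigl\{\Psi,\ P_0+a_0\dv(t),\ \dots,\
 P_{n-1}+a_{n-1}\dv(t)\bigr\}.
\]
We work on a smooth model on which $Y$ is smooth and all the maps
$f_k$ are morphisms.

\begin{lemma}[Seshadri bound]\label{lem:seshadri}
If $y\in Y$ is general, then $(\Lambda^d\cdot F)\ge1$ for every
subvariety $F\subset Y$ of dimension $d\ge1$ through $y$.
\end{lemma}

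\begin{proof}
Put $R=\Lambda-\Psi$. By Lemma~\ref{lem:nef}(ii), the divisors $R$ and
$R+f_k^*N_k$ are effective and do not contain $Y$. We may assume that
they do not contain $y$, and that $Y\to S_0$ is an isomorphism near $y$.

Let $F\subset Y$ be a curve through $y$, with normalization
$\widetilde F$. Let $k$ be the largest index for which $f_k(F)$ is a
curve. Then $\Gamma=f_k(F)$ is a smooth component of a general fiber of
$S_k\to S_{k+1}$. Let $p\in\Gamma$ be the point given by
Lemma~\ref{lem:pole}. On $\widetilde F$, we have $R\ge0$ and
$R\ge-f_k^*N_k$. Thus $R|_{\widetilde F}$ is at least the pullback of
$p$, and
\[
 \Lambda\cdot F\ge R\cdot F\ge\deg(\widetilde F\to\Gamma)\ge\mult_yF.
\]
The Seshadri constant of $\Lambda|_Y$ at $y$ is therefore at least
one. The assertion follows from \cite[Proposition~5.1.9]{Laz}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
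Let $m\ge\kappa$, and choose a basis $s_1,\dots,s_h$ of $H^0(X,mL)$
adapted to the filtration defined by $v$. The rational functions
\[
 g_i=(s_i/s_1)\,t^{v(s_1)-v(s_i)}
\]
are units along $Y$. Their restrictions to $Y$ are linearly
independent, by the formula following \eqref{eq:reduced}.
Pass to a model on which the $g_i$ define a morphism to $\PP^{h-1}$,
and let $\Phi$ be the pullback of the hyperplane class. Let $r$ be the
dimension of the image of $Y$.

Suppose that $r=n$. Then $n$ of the restrictions $g_i|_Y$ are
algebraically independent. The corresponding ratios $s_i/s_1$ satisfy
\eqref{eq:monomial}, so $v\in\cQ_m$.

Suppose that $r<n$. The image of $Y$ is nondegenerate, so its degree
is at least $h-r$. Lemma~\ref{lem:seshadri}, applied to general
fibers, gives
\begin{equation}\label{eq:lower}
 \Lambda^{n-r}\cdot\Phi^r\cdot Y\ge h-r\ge\frac{m^nV}{2\,n!}.
\end{equation}
Since $\Lambda$ and $\Phi$ are nef, the left-hand side is at most the
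same intersection number on a general fiber $\pi:X'\to X$ over $\PP^1$.
On that fiber, $\Phi=\pi^*(mL)$. By \eqref{eq:contact} and
Lemma~\ref{lem:nef}(iii), the pushforward of $\Lambda|_{X'}$ is at most
$G+D|_X$. The negativity lemma shows that
$C_1b\,\pi^*L-\Lambda|_{X'}$ is pseudoeffective, with $C_1\le C$.
Replacing the nef factors one at a time gives
\[
 \Lambda^{n-r}\cdot\Phi^r\cdot Y\le(C_1b)^{n-r}m^rV.
\]
Together with \eqref{eq:lower}, this forces $m\le2\,n!\,C_1b$.
\end{proof}

\section{Stability criteria and quantitative testing}

\begin{corollary}[Support of the quantized measures]\label{cor:support}
Let $\theta=0$ or $\theta=K_X-\sigma L$. Let $\beta\ge1$ be such that
$\eta=\beta\omega+\theta$ is ample, and let $\phi\in\cH$. The measure
$\MA_\eta(P_\eta(\beta\phi+A_X))$ is supported on finitely many
divisorial valuations in $\cQ_m$, for every $m\ge C\beta$.
\end{corollary}

\begin{proof}
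Let $\phi$ be determined by a relatively nef class $\mathcal L$ on
$\cY$. The vertical divisor $\sum b_YA_X(v_Y)Y$ is numerically
equivalent to $K_\cY+\cY_{0,\red}+\cY_\infty-K_X$, where classes on $X$
are pulled back to $\cY$. Thus the class in \eqref{eq:mass} is
\[
 N=K_\cY+\cY_{0,\red}+\cY_\infty+(\beta\mathcal L+\theta-K_X+l\cY_0),
 \qquad l\gg0.
\]
A component $Y$ with positive mass is not contained in
$\mathbf B_+(N)$. This remains true after adding a nef class.
Choose $C_0\le C$ such that $C_0L+\theta-K_X$ is ample. Add $C_0L$, a
small ample class on $\cY$, and a further multiple of $\cY_0$.
The term in parentheses can thus be made an ample rational class $M$,
with $bL-M|_X$ ample for some $b\le C\beta$.
Proposition~\ref{prop:degree} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:bounded} and
Corollary~\ref{cor:criterion}]
Part~(i) is Corollary~\ref{cor:support} with $\theta=0$.
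Denote its constant by $C_1$, and put $\beta=m/C_1$.
The first inequality in (ii) is \eqref{eq:threshold}.

Let $0<\varepsilon\le1$, and choose a nonconstant $\phi\in\cH$ with
$\cM(\phi)\le(\lambda_\infty+\varepsilon)J(\phi)$. Then
$e_\beta(\phi)\le H(\phi)\le C_2J(\phi)$.
Lemma~\ref{lem:comparison} gives
\[
 \cM(\psi_\beta)\le
 \Bigl(\lambda_\infty+\varepsilon+\frac{C_3}\beta\Bigr)J(\phi),\qquad
 1-\frac{C_2}\beta\le\frac{J(\psi_\beta)}{J(\phi)}\le1.
\]
If $\beta>\max\{1,2C_2\}$, part~(i) shows that $\psi_\beta$ is a
competitor for $\lambda^{(m)}$. Hence
$\lambda^{(m)}\le\lambda_\infty+\varepsilon+C_4/\beta$.
Letting $\varepsilon\to0$ proves (ii).

By (ii), $\lambda_\infty>0$ if and only if $\lambda^{(m)}>C/m$ for
some $m\ge C$. The inequality $\lambda_\infty>0$ is equivalent to the
existence of a unique cscK metric
\cite{Tru}, \cite[Corollary~1.1]{LZ}.
\end{proof}

\section{Optimal measures}

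Put $\theta=K_X-\sigma L$ and
$\cM_\theta(\nu)=\Ent(\nu)+\nabla_\theta\|\nu\|$. By the definition of
$\sigma$, this functional is nonnegative on $\mathcal M^1$, and its
zeros are the optimal measures. Fix an optimal $\mu=\MA(\phi)$ with
$\sup\phi=0$. Fix $\beta\ge1$ with $\eta=\beta\omega+\theta$ ample, and set
\[
 \mathcal F(\nu)=\Ent(\nu)+\|\nu\|_\eta+\beta\int\phi\,d\nu.
\]

\subsection{The domination inequality}

\begin{lemma}[Minimizing sequences]\label{lem:minimizing}
The functional $\mathcal F$ has a unique minimizer
$\nu_\beta\in\mathcal M^1$. Every minimizing sequence converges to
$\nu_\beta$ strongly and in entropy.
\end{lemma}

\begin{proof}
The last term of $\mathcal F$ grows sublinearly in the energy. Hence
$\mathcal F$ is bounded below, and minimizing sequences have bounded
energy. If $u\in\cE^1(\eta)$ is the potential of $(\nu+\nu')/2$, then
\[
 \mathcal F(\nu)+\mathcal F(\nu')
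 -2\mathcal F\Bigl(\frac{\nu+\nu'}2\Bigr)=J_\nu(u)+J_{\nu'}(u).
\]
By \eqref{eq:IJ}, every minimizing sequence is Cauchy, and all have
the same limit. The last two terms of $\mathcal F$ are strongly
continuous, and the entropy is lower semicontinuous. The limit is
therefore a minimizer, and the entropies converge.
\end{proof}

\begin{lemma}[Brunn--Minkowski inequality at a vertex]\label{lem:BM}
In the setting of Section~\ref{sec:models}, suppose that $a$ is tight
for $\eta_1$ and that $p_v(\eta_2,a')>0$. Then
\[
 p_v(\eta_1+\eta_2,a+a')^{1/n}
 \ge p_v(\eta_1,a)^{1/n}+p_v(\eta_2,a')^{1/n}.
\]
\end{lemma}

\begin{proof}
Let $v=v_Y$, and let $N_1,N_2$ be the big classes in \eqref{eq:mass}.
We have $Y\not\subset\mathbf B_+(N_2)$. By tightness, the asymptotic
order of $N_1$ along $Y$ is zero. Hence
$Y\not\subset\mathbf B_+(N_1+A)$ for every ample class $A$ on $\cY$.
The $n$th root of the restricted volume is concave and homogeneous on
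the classes whose augmented base locus does not contain $Y$
\cite[Theorem~A]{ELMNP}. Apply this to $N_1+A$ and $N_2$, and let
$A\to0$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:domination}]
Choose finitely supported divisorial measures $\mu_j'$ converging to
$\mu$ strongly and in entropy. Choose a minimizing sequence $\nu_j'$
for $\mathcal F$ of the same kind. Let $\Sigma_j$ be the vertex set of
an SNC model containing both supports, and let
$\varepsilon_j\downarrow0$. Put $\theta'=\theta+\omega$ and
$f=A_X+\phi$. Let $\mu_j$ minimize the continuous function
\[
 \mathcal G_j(\nu)=\int f\,d\nu
 +\frac{\|\nu\|_{\omega+\varepsilon_j\theta'}-\|\nu\|}{\varepsilon_j}
\]
on the simplex $\Prob(\Sigma_j)$.

By \eqref{eq:derivative}, uniformly in $\nu$,
\[
 \mathcal G_j(\nu)=\cM_\theta(\nu)+J_\nu(\phi)+E(\phi)+o(1)\|\nu\|.
\]
Thus $\mathcal G_j(\mu_j)\le\mathcal G_j(\mu_j')=E(\phi)+o(1)$.
We have $\cM_\theta\ge0$, and $J_\nu(\phi)-\|\nu\|/2$ is bounded below.
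It follows that $\|\mu_j\|$ is bounded and $J_{\mu_j}(\phi)\to0$.
Hence $\mu_j\to\mu$ strongly, and the normalized potentials $\phi_j$
of $\mu_j$ converge strongly to $\phi$.

Fix a large $j$, write $\varepsilon=\varepsilon_j$, and put
$a=\phi_j|_{\Sigma_j}$. This vector is tight for $\omega$.
For $\nu\in\Prob(\Sigma_j)$, we have
$\|\nu\|\ge E(\phi_j)-\int a\,d\nu$, with equality at $\mu_j$. Therefore
\[
 \varepsilon\mathcal G_j(\mu_j)\le\varepsilon\mathcal G_j(\nu)
 \le\|\nu\|_{\omega+\varepsilon\theta'}
 +\int(a+\varepsilon f)\,d\nu-E(\phi_j),
\]
with equalities at $\nu=\mu_j$. By \eqref{eq:duality}, $\mu_j$ is the
Monge--Amp\`ere measure of both $P_\omega(a)$ and
$P_{\omega+\varepsilon\theta'}(a+\varepsilon f)$.

Put $\gamma=\beta-1$ and $\nu_j=\MA_\eta(P_\eta(\gamma a+f))$. We have
\[
 (\omega+\varepsilon\theta',\,a+\varepsilon f)
 =(1-\varepsilon\gamma)(\omega,a)+\varepsilon(\eta,\gamma a+f).
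\]
Let $V_\varepsilon=((\omega+\varepsilon\theta')^n)$. At every atom $v$
of $\nu_j$, Lemma~\ref{lem:BM} gives
\[
 (V_\varepsilon\mu_j\{v\})^{1/n}
 \ge(1-\varepsilon\gamma)(V\mu_j\{v\})^{1/n}
 +\varepsilon\bigl((\eta^n)\nu_j\{v\}\bigr)^{1/n}.
\]
Consequently,
\begin{equation}\label{eq:discrete}
 (\eta^n)\,\nu_j\le
 \Bigl(\gamma V^{1/n}
 +\frac{V_\varepsilon^{1/n}-V^{1/n}}\varepsilon\Bigr)^n\mu_j.
\end{equation}
The coefficient on the right converges to $(\beta+c)^nV$.

By \eqref{eq:duality}, $\nu_j$ minimizes
$\mathcal F(\nu)+\gamma\int(\phi_j-\phi)\,d\nu$ on $\Prob(\Sigma_j)$.
Compare it with $\nu_j'$. The consequences of \eqref{eq:holder} in
Section~\ref{sec:measures} show first that the $\nu_j$ have bounded
energy, and then that $\mathcal F(\nu_j)\le\mathcal F(\nu_j')+o(1)$.
Thus $\nu_j\to\nu_\beta$ by Lemma~\ref{lem:minimizing}.
Passing to the limit in \eqref{eq:discrete} proves
\eqref{eq:domination}.
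\end{proof}

\subsection{Limits with converging entropy}

If $v$ satisfies \eqref{eq:monomial}, it is a log canonical place of
\[
 d\log h_1\wedge\dots\wedge d\log h_n=\frac W{s_0\cdots s_n},
 \qquad W\in H^0(X,K_X+(n+1)mL).
\]
Hence
\begin{equation}\label{eq:jacobian}
 A_X(v)=\sum_{j=0}^nv(s_j)-v(W).
\end{equation}
The next proof is a form of the generic limit construction used
in~\cite{BlJ}.

\begin{lemma}[Closure of $\cQ_m$]\label{lem:closure}
Let $v_i\in\cQ_m$ be a net converging to $v\in X^{\NA}$, with
$A_X(v_i)\to A_X(v)<\infty$. Then $v\in\cQ_m$.
\end{lemma}

\begin{proof}
Choose an ultrafilter refining the tails of the net, and let
$\widetilde\C$ be the corresponding ultrapower of $\C$. A section of
$kL$ over $\widetilde\C$ is represented by a family $(s^{(i)})$.
Put $\tilde v(s)=\lim v_i(s^{(i)})$. Izumi's inequality and the bound
on $A_X(v_i)$ show that this limit is finite for $s\ne0$. Thus
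$\tilde v$ is a valuation on $X_{\widetilde\C}$, trivial on
$\widetilde\C$, that extends $v$.

The tuples defining the $v_i$ give a tuple over $\widetilde\C$ for which
$\tilde v$ satisfies \eqref{eq:monomial}. By \eqref{eq:jacobian}, the log
discrepancy of $\tilde v$ is $\lim A_X(v_i)=A_X(v)$.
This tuple is defined over a finitely generated field $\mathbf k/\C$,
so $\tilde v|_{\mathbf k(X)}$ is an Abhyankar valuation over $\C$.
Abhyankar's inequality for $\mathbf k(X)/\C(X)$ shows that $v$ is also
Abhyankar. It is therefore monomial on some log smooth model.

The retraction of $\tilde v$ to the base change of this model is the
base change of $v$. The two valuations have the same log discrepancy,
so they coincide by \cite[Corollary~5.4]{JM}. Hence the initial forms
of $H^0(X,mL)$ for $v$ generate an algebra of transcendence degree
$n+1$, as they do for $\tilde v$. Choosing $n+1$ suitable elements of
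an adapted basis gives $v\in\cQ_m$.
\end{proof}

\begin{proof}[Completion of Theorem~\ref{main:domination}]
The polynomials $(\beta+c)^nV$ and $((\beta L+\theta)^n)$ have the same
two leading coefficients. All their coefficients are bounded by $C$.
Their ratio is thus at most $1+C/\beta^2$ for $\beta\ge C$.

We claim that $\nu_\beta(\cQ_m)=1$ for $m\ge C\beta$.
Choose normalized $\phi_j\in\cH$ converging strongly to $\phi$, and put
$\rho_j=\MA_\eta(P_\eta(\beta\phi_j+A_X))$. This measure minimizes
$\mathcal F(\nu)+\beta\int(\phi_j-\phi)\,d\nu$ on $\mathcal M^1$.
As above, $(\rho_j)$ is a minimizing sequence for $\mathcal F$.
It converges to $\nu_\beta$ strongly and in entropy.
Each $\rho_j$ is supported in $\cQ_m$ by Corollary~\ref{cor:support}.

Let $\mathcal Z\subset X^{\NA}\times[0,\infty]$ be the closure of the
graph of $A_X$ over $\cQ_m$. By Lemma~\ref{lem:closure}, $\cQ_m$ is the
Borel set of those $v$ with $A_X(v)<\infty$ and
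$(v,A_X(v))\in\mathcal Z$. Push $\rho_j$ forward to this graph, and let
$\tilde\rho$ be a weak cluster point. Its first marginal is
$\nu_\beta$. Lower semicontinuity gives $s\ge A_X(v)$ for
$(v,s)\in\mathcal Z$, while
\[
 \int s\,d\tilde\rho\le\lim_j\Ent(\rho_j)=\Ent(\nu_\beta)<\infty.
\]
Thus $s=A_X(v)<\infty$ almost everywhere, which proves the claim.

For large $m$, take $\beta=m/C$. Inequality~\eqref{eq:domination} gives
$1=\nu_\beta(\cQ_m)\le(1+C'/m^2)\mu(\cQ_m)$. Increasing the constant
covers the remaining values of $m$.
\end{proof}

\end{document}
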